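\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{The sharp Liouville theorem for\\ Lane--Emden equations with Pucci operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the equation ${\cal M}^\pm_{\lambda,\Lambda}(D^2u)+u^p=0$ has no positive solution in $\R^n$ when $p$ lies below the radial critical exponent of Felmer and Quaas, and that at the critical exponent every positive solution is radial. No decay or boundedness is assumed. Both results also hold for the degenerate Pucci maximal operators of order $k$. These include the sum of the $k$ largest eigenvalues of the Hessian, whose critical exponent is $\frac{k+2}{k-2}$.
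\end{abstract}

\paragraph{AMS Classification:} 35J60, 35B53, 35B33, 35J70, 35D40

\paragraph{Keywords:} Pucci operators, Liouville theorems, critical exponents, gradient bounds, viscosity solutions

\section{Introduction}

The subject of this paper is the set of positive viscosity solutions of
\begin{equation}\label{LE}
F(D^2u)+u^p=0,\qquad p>1,
\end{equation}
in the whole of $\R^n$, where $F$ is an extremal operator of Pucci type. We ask whether the radial solutions determine the range of existence, and whether they are the only solutions at the endpoint of that range.

For the Laplacian both answers are affirmative. Gidas and Spruck \cite{GS} excluded positive solutions for $p<\frac{n+2}{n-2}$, and Caffarelli, Gidas and Spruck \cite{CGS} classified them for $p=\frac{n+2}{n-2}$. Their proofs rest on integral identities and on the Kelvin transform, neither of which is available for Pucci operators.

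Let $e_1(X)\le\dots\le e_n(X)$ be the eigenvalues of a symmetric matrix $X$, and let $0<\lambda\le\Lambda$. Galise and Vitolo \cite{GV} introduced the maximal operator of order $k$,
$$
{\cal P}^+_{\lambda,\Lambda|k}(X)=\sum_{i=n-k+1}^n\left(\Lambda e_i^+(X)-\lambda e_i^-(X)\right).
$$
For $k=n$ this is the Pucci operator ${\cal M}^+_{\lambda,\Lambda}$, and for $\lambda=\Lambda=1$ it is the truncated Laplacian ${\cal P}^+_k$. We write ${\cal M}^-_{\lambda,\Lambda}(X)=-{\cal M}^+_{\lambda,\Lambda}(-X)$ and consider the two cases
\begin{equation}\label{cases}
\begin{array}{lll}
F={\cal P}^+_{\lambda,\Lambda|k},&\quad 3\le k\le n,&\quad \alpha=\frac\lambda\Lambda(k-1)-1;\\[1.5ex]
F={\cal M}^-_{\lambda,\Lambda},&\quad 3\le k=n,&\quad \alpha=\frac\Lambda\lambda(k-1)-1.
\end{array}
\end{equation}
We always assume $\alpha>0$, so that $|x|^{-\alpha}$ is the fundamental solution of $F$. If $\alpha\le0$, comparison with the fundamental solution shows that (\ref{LE}) does not even have a positive entire supersolution.

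Let $U(r)$ be the radial solution with $U(0)=1$, $U'(0)=0$ of the corresponding Pucci equation ${\cal M}^\pm_{\lambda,\Lambda}(D^2U)+U^p=0$ in $\R^k$. Let $R\le\infty$ be its first zero. Felmer and Quaas \cite[Theorems 1.1 and 1.2]{FQ} proved that there is a finite exponent $p^*>1+\frac2\alpha$ such that
\begin{equation}\label{FQ}
\begin{split}
&R<\infty\quad\text{if and only if}\quad p<p^*;\\
&\text{if $p=p^*$, then}\quad \lim_{r\to\infty}r^\alpha U(r)=c_*\in(0,\infty).
\end{split}
\end{equation}
See also \cite{MNP}. For $\lambda=\Lambda$ these facts are classical, with $p^*=\frac{k+2}{k-2}$. In general no formula for $p^*$ is known. We set
$$
\mu=\frac2{p-1},\qquad U_a(r)=aU(a^{1/\mu}r)\quad(a>0).
$$

Our first result shows that $p^*$ is also the threshold for solutions without symmetry.

\begin{theorem}\label{th1}
Let $F$ be as in (\ref{cases}), with $\alpha>0$. Equation (\ref{LE}) has a positive viscosity solution in $\R^n$ if and only if $p\ge p^*$. Moreover, if $1<p<p^*$, every nonnegative solution in an open set $\Omega\ne\R^n$ satisfies
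\begin{equation}\label{universal}
u(x)\le C\,{\rm dist}(x,\partial\Omega)^{-\frac2{p-1}},
\end{equation}
where $C$ depends only on $n$, $F$ and $p$.
\end{theorem}

For ${\cal M}^\pm_{\lambda,\Lambda}$, nonexistence was obtained by Cutr\`\i\ and Leoni \cite{CL} in the range $p\le1+\frac2\alpha$; see \cite{AS} for extensions. That range is optimal for supersolutions, so arguments that use only the differential inequality cannot go further. To our knowledge, the problem of closing the gap $1+\frac2\alpha<p<p^*$ has been open since \cite{FQ}. This gap is what restricts the exponents in the existence theory of Quaas and Sirakov \cite{QS}. For ${\cal P}^+_k$, Birindelli, Galise and Leoni \cite{BGL} found the threshold $\frac k{k-2}$ for supersolutions and $\frac{k+2}{k-2}$ for radial solutions, leaving the same gap.

The second result describes all solutions at the threshold.

\begin{theorem}\label{th2}
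Let $F$ be as in (\ref{cases}), with $\alpha>0$, and let $p=p^*$. Every positive viscosity solution of (\ref{LE}) in $\R^n$ has the form
$$
u(x)=U_a(|x-x_0|)
$$
for some $a>0$ and $x_0\in\R^n$.
\end{theorem}

For example, up to translation and scaling, the only positive entire solution of ${\cal P}^+_k(D^2u)+u^{\frac{k+2}{k-2}}=0$ is
$$
u(x)=\Big(1+\frac{|x|^2}{k(k-2)}\Big)^{-\frac{k-2}2}.
$$
The minimal operators of order $k<n$ have no such threshold and are therefore omitted from (\ref{cases}). Indeed, for them $\big(1+\frac{p-1}{2k\Lambda}|x|^2\big)^{-1/(p-1)}$ is a solution for every $p>1$; compare \cite{BGL}.

In \cite{GV} the operator is written as a maximum, over $k$-dimensional subspaces, of Pucci operators acting on those subspaces. Radial solutions in $\R^k$ then become barriers in $\R^n$, and a small multiple of a singular barrier removes an exceptional set from the maximum principle. We use the same representation, but take as radial variable the distance between two moving points.

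Write $u=U_a\circ\rho_a$, with $a>\sup u$. For $p<p^*$ the Lipschitz constant of $\rho_a$ is small when $a$ is large, and we show that it cannot cross the value $1$ as $a$ decreases. Consequently a radial solution touches $u$ from below at a maximum point, and the two coincide. At the critical exponent we must also control a limit function with a pole. This is done with the extended maximum principle argument of \cite{GV}.

Several other ideas come from earlier work. Comparison of the gradient with that of a one-dimensional model goes back to Modica \cite{Mo} and, with radial models, to Kr\"oger \cite{Kr} and Bakry and Qian \cite{BQ}. Two-point arguments were developed by Ishii and Lions \cite{IL}, Andrews and Clutterbuck \cite{AC}, and Andrews and Xiong \cite{AX}. For the Laplacian, Lu \cite{Lu} reached the full subcritical range by pointwise gradient estimates. Our rescaling arguments follow \cite{PQS} and the analysis of isolated blow-up points due to Schoen and Li (see \cite{Li}), with the gradient comparison taking the place of the Pohozaev identity.

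Sections \ref{S2} and \ref{S3} contain the properties of the operators and of viscosity solutions that we need, and Section \ref{S4} deals with radial solutions. The gradient bounds are proved in Section \ref{S5}. Theorem \ref{th1} is proved in Section \ref{S6} and Theorem \ref{th2} in Section \ref{S7}.

\section{Pucci operators of order $k$}\label{S2}

Multiplying $\lambda$ and $\Lambda$ by a common factor amounts to a dilation of $x$. We may therefore assume $\lambda=1$ in the first case of (\ref{cases}), and put $\omega=\Lambda$. In the second case we assume $\Lambda=1$, and put $\omega=\lambda$. In both cases
$$
F(X)=\sum_{i=n-k+1}^n g(e_i(X)),\qquad g(s)=\omega s^+-s^-,\qquad \omega(\alpha+1)=k-1,
$$
and the slopes of $g$ are $\lambda$ and $\Lambda$.

Let $W$ be a $k$-dimensional subspace, with orthogonal projection $P_W$. We denote by $F_W(X)$ the sum of $g$ over the $k$ eigenvalues of the restriction of the quadratic form $X$ to $W$. Since $g$ is increasing, the Courant--Fischer formula gives the representation
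\begin{equation}\label{rep}
F(X)=\max_{\dim W=k}F_W(X);
\end{equation}
compare \cite[Section 2]{GV}. Each $F_W$ is a uniformly elliptic Pucci operator on $W$. Thus, for all symmetric $X$ and $N$,
\begin{equation}\label{ell}
F_W(X+N)-F_W(X)={\rm Tr}(AN)\quad\text{for some $A$ with }\lambda P_W\le A\le\Lambda P_W.
\end{equation}
The operator $F$ is degenerate elliptic, Lipschitz continuous, positively homogeneous and invariant under rotations. By (\ref{rep}) and (\ref{ell}) it satisfies
\begin{equation}\label{SC}
F(X+N)-F(X)\le{\cal P}^+_{\lambda,\Lambda|k}(N).
\end{equation}

Although $F$ is degenerate for $k<n$, it has a uniformly elliptic lower bound at the Hessians of our radial barriers. Put $\lambda_1=\lambda\frac{k-1}{n-1}$.

\begin{lemma}\label{support}
Let $Z=s\,\nu\otimes\nu+t(I-\nu\otimes\nu)$, with $|\nu|=1$ and $s\ge t$. Then $F(Z)=g(s)+(k-1)g(t)$, and for every symmetric $N$
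$$
F(Z+N)\ge F(Z)+{\cal M}^-_{\lambda_1,\Lambda}(N).
$$
\end{lemma}

\begin{proof}
The first assertion is clear. Complete $\nu$ to an orthonormal basis, and let $W$ be spanned by $\nu$ and $k-1$ other basis vectors. Then $F_W(Z)=F(Z)$. By (\ref{rep}) and (\ref{ell}),
$$
F(Z+N)\ge F(Z)+{\rm Tr}(A_WN),\qquad \lambda P_W\le A_W\le\Lambda P_W.
$$
The average of $A_W$ over all such $W$ lies between $\lambda_1I$ and $\Lambda I$.
\end{proof}

In particular, $F(D^2|x|^{-\alpha})=0$ for $x\neq0$.

\section{Viscosity solutions and doubling of variables}\label{S3}

All sub- and supersolutions below are continuous and are understood in the viscosity sense. We use the closed semijets $\overline J^{2,\pm}$ and the stability of solutions under locally uniform limits, as in \cite{CIL}.

By (\ref{SC}) and \cite[Lemma 3.1 and Proposition 4.1]{GV}, the \emph{comparison principle} holds in bounded domains: if $v,w\in C(\overline\Omega)$ and $F(D^2v)\ge0\ge F(D^2w)$ in $\Omega$, then $v-w\le\max_{\partial\Omega}(v-w)$. Hence, if $v\ge0$ and $F(D^2v)\le0$ in $B_L(z)$, where $L\le\infty$, then
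\begin{equation}\label{Had}
v(x)\ge s^\alpha\Big(\min_{\partial B_s(z)}v\Big)\left(|x-z|^{-\alpha}-L^{-\alpha}\right)\quad\text{for }0<s\le|x-z|<L.
\end{equation}

We call $w$ a \emph{uniform supersolution} if ${\cal M}^-_{\lambda_1,\Lambda}(D^2w)\le0$. A nonnegative uniform supersolution in a connected open set $D$ has the following two properties, by \cite[Theorem 4.8 and Proposition 4.9]{CC} and a chain of balls.
\begin{itemize}
\item \emph{Strong minimum principle.} If $w$ vanishes at a point, then $w\equiv0$.
\item \emph{Weak Harnack inequality.} If $D'\subset D$ is compact and $|\{w\ge1\}\cap D'|\ge\delta>0$, then $w\ge c$ in $D'$. Here $c>0$ depends only on $n,\lambda_1,\Lambda,\delta,D$ and $D'$.
\end{itemize}
Applying Lemma \ref{support} to test functions gives the next statement.

\begin{lemma}\label{diff}
Let $f$ be continuous and $F(D^2v)\le f$. Let $V$ be a $C^2$ function, radial about some point, with $V''\ge V'/r$ and $F(D^2V)\ge f$. Then $v-V$ is a uniform supersolution.
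\end{lemma}

Taking $V=0$, we see that a nonnegative solution of (\ref{LE}) in a connected open set is either positive or identically zero.

All our gradient bounds derive from the following lemma. For $t>0$ let
$$
\phi_t(s)=\frac s{1+ts^+}.
$$
This function is increasing, concave and $1$-Lipschitz on $\R$, and $\phi_t(1/r)=1/(r+t)$ for $r>0$.

\begin{lemma}\label{two}
Let $\rho_1,\rho_2$ be continuous and let $\varphi$ be of class $C^2$. Suppose that
$$
\rho_2(y)-\rho_1(x)-\varphi(|x-y|)
$$
has an interior local maximum at $(\bar x,\bar y)$, with
$$
d=|\bar y-\bar x|>0,\qquad\varphi'(d)=1,\qquad\varphi''(d)=-2c\le0.
$$
Put $\nu=(\bar y-\bar x)/d$. For every $t\in(0,d)$ there exist $(\nu,X)\in\overline J^{2,-}\rho_1(\bar x)$, $(\nu,Y)\in\overline J^{2,+}\rho_2(\bar y)$ and $h\in\R$ such that, for all $\sigma\in\R$,
\begin{align}
F(\sigma\,\nu\otimes\nu-X)&\le\max\{g(\sigma),-h\}-(k-1)h,\label{twoX}\\
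F(\sigma\,\nu\otimes\nu-Y)&\ge g(\sigma)-(k-1)\phi_t(h)+\lambda c.\label{twoY}
\end{align}
\end{lemma}

\begin{proof}
Let $P=I-\nu\otimes\nu$. The Hessian of $\varphi(|z|)$ at $z=\bar y-\bar x$ is $Q=P/d-2c\,\nu\otimes\nu$. For small $\eps>0$ we have $Q+2\eps Q^2\le P/t-c\,\nu\otimes\nu$. Hence \cite[Theorem 3.2]{CIL} provides $X$ and $Y$ in the stated semijets such that
\begin{equation}\label{CI}
\langle Y\zeta,\zeta\rangle-\langle X\xi,\xi\rangle\le\frac1t|P(\zeta-\xi)|^2-c\langle\zeta-\xi,\nu\rangle^2\qquad\forall\,\xi,\zeta\in\R^n.
\end{equation}
The choice $\zeta=0$ gives $\langle X\xi,\xi\rangle\ge-|P\xi|^2/t$. Therefore $m=\langle X\nu,\nu\rangle\ge0$, and $X\nu=0$ if $m=0$. Put $l=PX\nu/m$ if $m>0$, and $l=0$ otherwise. The matrix
$$
Z=X-m(\nu+l)\otimes(\nu+l)
$$
satisfies $Z\le X$ and $Z\nu=0$.

Given $\zeta$, let $\xi'=(I+tZ^+)^{-1}P\zeta$ and $\xi=\xi'-\langle\xi',l\rangle\nu$. Then $\xi'\perp\nu$ and $\xi\perp\nu+l$, so that $\langle X\xi,\xi\rangle=\langle Z\xi',\xi'\rangle$. Computing in an eigenbasis of $Z$, we find
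$$
\langle Z\xi',\xi'\rangle+\frac1t|P\zeta-\xi'|^2=\langle\phi_t(Z)\zeta,\zeta\rangle .
$$
Moreover $\langle\zeta-\xi,\nu\rangle=\langle\zeta,\tilde\nu\rangle$, where $\tilde\nu=\nu+(I+tZ^+)^{-1}l$. Thus (\ref{CI}) yields
\begin{equation}\label{Ric}
Y\le\phi_t(Z)-c\,\tilde\nu\otimes\tilde\nu,\qquad\langle\tilde\nu,\nu\rangle=1.
\end{equation}

Let $\kappa_1\le\dots\le\kappa_{n-1}$ be the eigenvalues of $Z$ on $\nu^\perp$, and define
$$
h_j=-g(-\kappa_j),\qquad h=\frac1{k-1}\sum_{j=1}^{k-1}h_j.
$$
The $k$ largest eigenvalues of $\sigma\,\nu\otimes\nu-Z$ are $-\kappa_1,\dots,-\kappa_{k-1}$, together with either $\sigma$ or (only if $k<n$) $-\kappa_k$. In the latter case $g(-\kappa_k)\le-h$. Since $X\ge Z$, we obtain (\ref{twoX}).

Let $W$ be spanned by $\nu$ and by orthonormal eigenvectors in $\nu^\perp$ for $\kappa_1,\dots,\kappa_{k-1}$. Then $|P_W\tilde\nu|\ge1$, so (\ref{rep}), (\ref{ell}) and (\ref{Ric}) give
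$$
F(\sigma\,\nu\otimes\nu-Y)\ge g(\sigma)+\sum_{j=1}^{k-1}g(-\phi_t(\kappa_j))+\lambda c.
$$
We have $g(-\phi_t(\kappa_j))=-\phi_t(h_j)$. Indeed, $h_j=\kappa_j$ if $\kappa_j\ge0$, whereas $\phi_t$ fixes both $\kappa_j$ and $h_j$ if $\kappa_j<0$. Inequality (\ref{twoY}) now follows from the concavity of $\phi_t$.
\end{proof}

\section{Radial solutions}\label{S4}

For decreasing functions the radial Pucci equation in $\R^k$ reads
\begin{equation}\label{ODE}
g(V'')+(k-1)\frac{V'}r+|V|^p=0.
\end{equation}
Since $g^{-1}$ is Lipschitz, uniqueness and continuous dependence hold for $r>0$. A \emph{profile} is a solution $V\in C^2[r_1,r_2]$ of (\ref{ODE}), with $0<r_1<r_2<\infty$, such that
$$
V\ge0,\qquad V'<0,\qquad V''>V'/r\qquad\text{on }[r_1,r_2].
$$
Its rescalings $V_a(r)=aV(a^{1/\mu}r)$ are again profiles. We express their slopes as functions of the height:
\begin{equation}\label{psi}
\psi_a(s)=\left|V_a'(V_a^{-1}(s))\right|=a^{1+1/\mu}\psi_1(s/a).
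\end{equation}

\begin{lemma}\label{Uprofile}
The restriction of $U$ to any compact interval $[r_1,r_2]$ with $0<r_1<r_2\le R$ is a profile. In particular, $U(|x|)$ is a classical solution of (\ref{LE}) in the ball $B_R$ of $\R^n$.
\end{lemma}

\begin{proof}
The equation gives $U''(0)=-1/k$. For small $r>0$, therefore, $U$ is decreasing and concave, and
$$
-r^{k-1}U'(r)=\int_0^rs^{k-1}U^p\,ds>\frac{r^k}kU(r)^p.
$$
So $w=-kU'/r-U^p$ is positive near $0$. As long as $w\ge0$ and $r<R$, we have $U'<0$ and $w=g(U'')-g(U'/r)$. At a first zero of $w$ in $(0,R)$ we would have $(U'/r)'=0$, hence $w'=-pU^{p-1}U'>0$, which is impossible. If $R<\infty$, uniqueness gives $U'(R)<0$, so that $w(R)>0$ as well. The last assertion follows from Lemma \ref{support}.
\end{proof}

In the rest of this section $p=p^*$. Then $\alpha(p-1)>2$, that is, $\mu<\alpha$. Equation (\ref{ODE}) and the identity $g^{-1}\big((k-1)|U'|/r\big)=(\alpha+1)|U'|/r$ give
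$$
0\le\left(r^{\alpha+1}|U'|\right)'\le\lambda^{-1}r^{\alpha+1}U^p .
$$
Hence $r^{\alpha+1}|U'|$ increases to a limit, which equals $\alpha c_*$ by (\ref{FQ}). It follows that $U''>0$ for large $r$. It also follows that, with $\psi_1=|U'|\circ U^{-1}$,
\begin{equation}\label{asym}
U(r)\le c_*r^{-\alpha},\qquad \lim_{s\to0}\frac{\psi_1(s)}{s^{1+1/\alpha}}=\alpha c_*^{-1/\alpha}.
\end{equation}
Although $U$ has no zero, it is a limit of profiles that do.

\begin{lemma}\label{approx}
Let $p=p^*$ and $r_1>0$. For small $\eps>0$ there is a profile $V^\eps$ on an interval $[r_1,R^\eps]$ with $V^\eps(R^\eps)=0$. As $\eps\to0$, $R^\eps\to\infty$ and $V^\eps\to U$ locally uniformly on $[r_1,\infty)$.
\end{lemma}

\begin{proof}
For convex functions, (\ref{ODE}) is equivalent to
\begin{equation}\label{convex}
\omega\,(r^{\alpha+1}V')'=-r^{\alpha+1}|V|^p.
\end{equation}
Put $Q=pU^{p-1}/\omega$. Fix $S>r_1$ so large that $\int_S^\infty rQ\,dr\le\alpha/8$ and, on $[S,\infty)$,
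$$
U''>0,\qquad-rU'\ge\frac\alpha2U,\qquad r^2U^{p-1}\le\frac\alpha8 .
$$
Let $V$ solve (\ref{convex}) for $r\ge S$, with $V(S)=U(S)-\eps$ and $V'(S)=U'(S)$. Put $w=U-V$. As long as $V\ge0$ and $w>0$, we have $w'\le0$, $w\le\eps$ and
$$
-r^{\alpha+1}w'(r)\le\eps\int_S^rs^{\alpha+1}Q\,ds.
$$
This gives $-rw'\le\alpha\eps/8$ and, after one more integration, $w\ge7\eps/8$. Since $U\to0$, the function $V$ has a first zero $R^\eps$. As $U(R^\eps)\le\eps$, we have $R^\eps\to\infty$.

On $[S,R^\eps]$ we have $\eps\le2w\le2U$, whence $-rV'\ge\alpha U/4$ and
$$
\omega V''\ge(k-1)\frac{\alpha U}{4r^2}-U^p>0.
$$
So $V$ is a profile on $[S,R^\eps]$. Continue it to $[r_1,S]$ as a solution of (\ref{ODE}). There it converges to $U$ in $C^2$ as $\eps\to0$, and Lemma \ref{Uprofile} completes the proof.
\end{proof}

\section{A priori gradient bounds}\label{S5}

We begin with the estimate that provides compactness. It is classical for $k=n$, and it was recently proved in \cite{Lip} for a class of degenerate operators containing the truncated Laplacians. We give a short proof for $F$.

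\begin{proposition}\label{Lip}
If $|u|\le M$ and $-M\le F(D^2u)\le M$ in $B_3$, then $u$ is Lipschitz in $B_1$ with constant $CM$, where $C$ depends only on $F$.
\end{proposition}

\begin{proof}
We may take $M=1$. Fix $x_0\in B_1$ and $L\ge3$, and let $\varphi(s)=L(s-s^2/4)$. It suffices to show that, for large $L$,
$$
u(x)-u(y)-\varphi(|x-y|)-8|x-x_0|^2\le0\quad\text{for }|x-x_0|\le\tfrac12,\ |x-y|\le1.
$$
A positive maximum would be attained at an interior point $(\bar x,\bar y)$, with $d=|\bar x-\bar y|>0$. Put $q=\varphi'(d)>0$. Apply Lemma \ref{two} to $\rho_1=(8|\cdot-x_0|^2-u)/q$, $\rho_2=-u/q$ and $\varphi/q$, so that $c=L/(4q)$. The differential inequalities give
$$
qF(-X)\ge-1-16k\Lambda,\qquad qF(-Y)\le1.
$$
Take $\sigma=0$. From (\ref{twoX}) we get $q(k-1)h^+\le1+16k\Lambda$. Since $\phi_t(h)\le h^+$, (\ref{twoY}) then gives $\lambda L/4\le2+16k\Lambda$. This is false for large $L$.
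\end{proof}

Near the fundamental solution we need a sharper bound, with an error linear in the perturbation.

\begin{proposition}\label{near}
There are constants $\eta_0,L>0$, depending only on $n$ and $F$, with the following property. If $0<\eta\le\eta_0$ and
$$
\big|w-|x|^{-\alpha}\big|\le\eta,\qquad-\eta\le F(D^2w)\le\eta\qquad\text{in }\{1<|x|<5\},
$$
then $|Dw|\le\alpha(1+L\eta)\,w^{1+1/\alpha}$ a.e. in $\{2<|x|<4\}$.
\end{proposition}

\begin{proof}
The constants $C_1$ and $C$ below do not depend on $L$ or $\eta$. For small $\eta_0$, the function $b=w^{-1/\alpha}$ satisfies $|b-|x||\le C_1\eta\le\frac12$. The chain rule
\begin{equation}\label{chain}
D^2w=\alpha b^{-\alpha-1}\Big(\frac{\alpha+1}b\,Db\otimes Db-D^2b\Big)
\end{equation}
transforms subjets of $b$ into superjets of $w$, and superjets into subjets.

Let $L\ge6C_1$, $L\eta\le1$ and $\varphi(s)=s+L\eta(s-s^2/2)$. Fix $x_0$ with $2<|x_0|<4$. We claim that, if $L$ is large enough,
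$$
b(y)-b(x)-\varphi(|x-y|)-32C_1\eta|x-x_0|^2\le0\quad\text{for }|x-x_0|\le\tfrac14,\ |x-y|\le\tfrac12 .
$$
Since $b(y)-b(x)\le|x-y|+2C_1\eta$, a positive maximum would be attained at an interior point $(\bar x,\bar y)$, with $d=|\bar x-\bar y|>0$. Put
$$
q=\varphi'(d)\in[1,2],\qquad r=b(\bar x)/q,\qquad s=b(\bar y)/q .
$$
Then $r,s\ge\frac14$ and $s\le r+d+2C_1\eta$.

Apply Lemma \ref{two} to $\rho_1=(b+32C_1\eta|\cdot-x_0|^2)/q$, $\rho_2=b/q$ and $\varphi/q$, so that $c\ge L\eta/4$. By (\ref{chain}) and the Lipschitz continuity of $F$,
$$
F\Big(\frac{\alpha+1}r\,\nu\otimes\nu-X\Big)\ge-C\eta,\qquad F\Big(\frac{\alpha+1}s\,\nu\otimes\nu-Y\Big)\le C\eta.
$$
Recall that $g(\frac{\alpha+1}r)=\frac{k-1}r$. Hence (\ref{twoX}) gives $h\le\frac1r+C\eta$, and so $\phi_t(h)\le\frac1{r+t}+C\eta$. Inserting this in (\ref{twoY}) and letting $t\to d$, we obtain
$$
\frac{\lambda L\eta}4\le C\eta+(k-1)\Big(\frac1{r+d}-\frac1s\Big)\le C\eta .
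$$
We fix $L$ so large that this fails, and then require $\eta_0\le1/L$. The claim follows. Taking $x=x_0$ in it gives $|Db|\le1+L\eta$ a.e. in $\{2<|x|<4\}$, which is the assertion.
\end{proof}

The main estimate compares the gradient of a solution with the slope of a profile at the same height.

\begin{proposition}\label{main}
Let $\Omega$ be $\R^n$ or an open ball, and let $u$ be a solution of (\ref{LE}) in $\Omega$ which is Lipschitz on $\overline\Omega$. Let $V$ be a profile on $[r_1,r_2]$, and let $0<a_0\le a_1$ satisfy
$$
a_1V(r_2)\le\inf_\Omega u,\qquad\sup_\Omega u<a_0V(r_1).
$$
Assume that, for some $\tau<1$:
\begin{itemize}
\item[(i)] $|Du|\le\tau\psi_{a_1}(u)$ a.e. in $\Omega$;
\item[(ii)] if $\Omega$ is a ball, there is a neighborhood $N$ of $\partial\Omega$ such that $|Du|\le\tau\psi_a(u)$ a.e. in $N\cap\Omega$, for all $a\in[a_0,a_1]$.
\end{itemize}
Then $V_{a_0}^{-1}\circ u$ is $1$-Lipschitz in $\Omega$.
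\end{proposition}

\begin{proof}
For $\theta<1$, let $V^\theta$ be the solution of
\begin{equation}\label{theta}
g(V'')+(k-1)\frac{V'}{\theta r}+|V|^p=0
\end{equation}
with the same Cauchy data as $V$ at $r_2$. As $\theta\to1$, $V^\theta\to V$ in $C^2[r_1,r_2]$. For $\theta$ close to $1$, therefore, $V^\theta$ satisfies
\begin{equation}\label{theta2}
V'<0,\qquad V''>\frac{V'}{\theta r},
\end{equation}
and the hypotheses on $u$ hold for $V^\theta$, with a larger $\tau<1$. It is enough to prove the conclusion for $V^\theta$ and then let $\theta\to1$. We drop the superscript, and note that (\ref{theta}) and (\ref{theta2}) also hold for each $V_a$.

Since $\Omega$ is convex, the Lipschitz constant of $\rho_a=V_a^{-1}\circ u$ is
$$
L(a)=\big\|\,|Du|/\psi_a(u)\big\|_{L^\infty(\Omega)}.
$$
By (\ref{psi}), $L$ is continuous on $[a_0,a_1]$, and $L(a_1)<1$ by (i). We shall prove that
\begin{equation}\label{gap}
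L(a)>1\quad\Longrightarrow\quad L(a)\ge1/\theta .
\end{equation}
The intermediate value theorem then gives $L(a_0)\le1$.

Suppose that $L(a)>1$, and write $\rho=\rho_a$. Then
$$
\sup_{x,y\in\overline\Omega}\big(\rho(y)-\rho(x)-|x-y|\big)>0 .
$$
If $\Omega$ is a ball, the supremum is attained at a pair $\bar x\ne\bar y$. Neither point lies on $\partial\Omega$: by (ii), moving such a point a small distance $\delta$ towards the other would increase the expression by at least $(1-\tau)\delta$.

If $\Omega=\R^n$, take a maximizing sequence $(x_i,y_i)$. The distances $|x_i-y_i|$ are bounded, because $\rho$ is bounded. Replace $u$ by a locally uniform limit of translates $u(\cdot+x_i)$. This is again a solution, with values in $[\inf u,\sup u]$. The corresponding $\rho$ has Lipschitz constant at most $L(a)$, and the supremum is now attained at a pair $\bar x\ne\bar y$.

In both cases we apply Lemma \ref{two} with $\rho_1=\rho_2=\rho$, $\varphi$ the identity and $c=0$. Put $r=\rho(\bar x)$, $s=\rho(\bar y)$ and $\sigma(\cdot)=V_a''/|V_a'|$. Since $u=V_a\circ\rho$ and $V_a'<0$, subjets of $\rho$ yield superjets of $u$, and conversely. (If $r$ or $s$ is an endpoint, first extend $V_a$ slightly as a $C^2$ function.) Dividing the viscosity inequalities by $|V_a'|$ and using (\ref{theta}), we get
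\begin{align*}
F(\sigma(r)\,\nu\otimes\nu-X)&\ge g(\sigma(r))-\frac{k-1}{\theta r},\\
F(\sigma(s)\,\nu\otimes\nu-Y)&\le g(\sigma(s))-\frac{k-1}{\theta s}.
\end{align*}
By (\ref{theta2}), $g(\sigma(r))>-\frac1{\theta r}$. If $h>\frac1{\theta r}$, the maximum in (\ref{twoX}) would thus equal $g(\sigma(r))$, contradicting the first inequality. Hence $h\le\frac1{\theta r}$. The second inequality and (\ref{twoY}) now give
$$
\frac1{\theta s}\le\phi_t(h)\le\frac1{\theta r+t}.
$$
Letting $t\to|\bar x-\bar y|$, we conclude that $\rho(\bar y)-\rho(\bar x)\ge|\bar x-\bar y|/\theta$. This proves (\ref{gap}).
\end{proof}

\section{The Liouville theorem}\label{S6}

At a maximum point the gradient bound forces equality with a radial solution.

\begin{lemma}\label{rigid}
Let $u$ be a positive solution of (\ref{LE}) in a convex open set $\Omega$, attaining its maximum $a$ at $x_0\in\Omega$. If $U_a^{-1}\circ u$ is $1$-Lipschitz, then $u(x)=U_a(|x-x_0|)$ for all $x\in\Omega$ with $|x-x_0|<a^{-1/\mu}R$.
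\end{lemma}

\begin{proof}
Since $U_a^{-1}(u(x_0))=0$, we have $U_a^{-1}(u(x))\le|x-x_0|$. Hence $w=u-U_a(|\cdot-x_0|)$ is nonnegative on the convex set in question, and $w(x_0)=0$. By Lemmas \ref{Uprofile} and \ref{diff}, with $f=-u^p$, it is a uniform supersolution. The strong minimum principle gives $w\equiv0$.
\end{proof}

\begin{proposition}\label{attained}
Let $1<p\le p^*$, and let $u$ solve (\ref{LE}) in $\R^n$ with $0\le u\le u(0)=1$. Then $p=p^*$ and $u(x)=U(|x|)$.
\end{proposition}

\begin{proof}
The function $u$ is positive, and it is globally Lipschitz by Proposition \ref{Lip}. Fix $a_0>1$, and choose $r_1>0$ with $a_0U(r_1)>1$. If $p<p^*$, let $V$ be the restriction of $U$ to $[r_1,R]$. If $p=p^*$, let $V=V^\eps$ be given by Lemma \ref{approx}, with $\eps$ small.

In both cases $V$ vanishes at its right endpoint, and $\psi_1$ has a positive lower bound. By (\ref{psi}), the hypotheses of Proposition \ref{main} hold for large $a_1$. Thus $V_{a_0}^{-1}\circ u$ is $1$-Lipschitz.

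Let $\eps\to0$ in the critical case, and then let $a_0\to1$. We find that $U^{-1}\circ u$ is $1$-Lipschitz. By Lemma \ref{rigid}, $u(x)=U(|x|)$ in $B_R$. Since $u$ is positive, $R=\infty$, and so $p=p^*$.
\end{proof}

We shall use a standard selection of points several times. Let $v\ge0$ be continuous on $\overline B_r(y)$, with $v(y)>0$, and let $\gamma>0$. Choose $z$ maximizing $(r-|x-y|)^\gamma v(x)$, and put $2\sigma=r-|z-y|$. Then
\begin{equation}\label{select}
\begin{split}
&B_\sigma(z)\subset B_r(y),\qquad v\le2^\gamma v(z)\ \text{ in }B_\sigma(z),\\
&v(z)\ge\Big(\frac r{2\sigma}\Big)^\gamma v(y)\ge v(y).
\end{split}
\end{equation}

\medskip
\noindent\emph{Proof of Theorem \ref{th1}.} For $p\ge p^*$, $U(|x|)$ is a positive entire solution, by (\ref{FQ}) and Lemma \ref{Uprofile}.

Let $p<p^*$. We claim that $r^\mu u(y)\le C$ for every nonnegative solution $u$ in a neighborhood of a ball $\overline B_r(y)$. This gives (\ref{universal}) and, as $r\to\infty$, the nonexistence of positive entire solutions.

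Suppose instead that $r_j^\mu u_j(y_j)\to\infty$. Choose $z_j$ and $\sigma_j$ by (\ref{select}), with $\gamma=\mu$, and put $M_j=u_j(z_j)$. The functions
$$
M_j^{-1}u_j\big(z_j+M_j^{-1/\mu}x\big)
$$
solve (\ref{LE}) in balls of radius $\sigma_jM_j^{1/\mu}\ge\frac12r_ju_j(y_j)^{1/\mu}\to\infty$. They are bounded by $2^\mu$ there and equal $1$ at the origin. By Proposition \ref{Lip}, a subsequence converges to a bounded, nonnegative, nonzero entire solution.

Rescale this solution so that its supremum is $1$. A limit of its translates along a maximizing sequence then attains the value $1$ at the origin. This contradicts Proposition \ref{attained}.\hfill$\Box$

\section{Isolated singularities and the critical exponent}\label{S7}

It remains to show that, for $p=p^*$, every positive entire solution attains its supremum. We first need the expansion of a solution of $F=0$ at a pole, including the constant term. For uniformly elliptic operators, results of this type are due to Labutin \cite{La} and to Armstrong, Sirakov and Smart \cite{ASS}.

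\begin{proposition}\label{pole}
Let $F(D^2G)=0$ in $B_1\setminus\{0\}$, and suppose that $|x|^\alpha G(x)$ lies between two positive constants. Then there are $c>0$ and $\beta\in\R$ such that
$$
G(x)=c|x|^{-\alpha}+\beta+o(1)\quad\text{as }x\to0,\qquad\beta\ge\min_{\partial B_{1/2}}\big(G-c|x|^{-\alpha}\big).
$$
\end{proposition}

\begin{proof}
Let $c=\liminf_{x\to0}|x|^\alpha G(x)$. Take points $x_i\to0$ realizing this lower limit, and put $r_i=|x_i|$. By Proposition \ref{Lip}, a subsequence of $r_i^\alpha G(r_ix)$ converges locally uniformly in $\R^n\setminus\{0\}$ to a solution $G_0\ge c|x|^{-\alpha}$, with equality at a point of $\partial B_1$. By Lemma \ref{diff} and the strong minimum principle, $G_0=c|x|^{-\alpha}$. Thus $G=(c+o(1))r_i^{-\alpha}$ on $\partial B_{r_i}$.

We now remove the pole from the maximum principle, as in the proof of \cite[Theorem 1.1]{GV}. Let $v$ and $w$ be any two of the solutions $c|x|^{-\alpha}$, $G(x)$ and $G(Ox)$, where $O$ is a rotation. For $\eps>0$, the function $v-w-\eps w$ tends to $-\infty$ uniformly on the spheres $\partial B_{r_i}$. Compare $v$ with $(1+\eps)w$ in $B_r\setminus\overline B_{r_i}$, let $i\to\infty$, and then let $\eps\to0$. This gives
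\begin{equation}\label{EMP}
v-w\le\max_{\partial B_r}(v-w)\quad\text{in }B_r\setminus\{0\},\qquad0<r<1.
\end{equation}

Let $H=G-c|x|^{-\alpha}$, and let $m(r)$ and $M(r)$ be its minimum and maximum on $\partial B_r$. By (\ref{EMP}), as $r$ decreases to $0$, $m(r)$ increases and $M(r)$ decreases. Let $m_0\le M_0$ be their limits.

Since $G$ is Lipschitz on $\partial B_{1/2}$, (\ref{EMP}) also gives $|G(Ox)-G(x)|\le C\|O-I\|$ in $B_{1/2}\setminus\{0\}$. Therefore
$$
|H(x)-H(y)|\le C|x-y|/s\qquad\text{if }|x|=|y|=s\le\tfrac12 .
$$
Suppose that $M_0>m_0$. Then every small sphere centered at $0$ contains a cap of fixed angular size on which $H\ge\frac12(m_0+M_0)$. The function $H-m(2r)$ is a nonnegative uniform supersolution in $B_{2r}\setminus\{0\}$. It is at least $\frac12(M_0-m_0)$ on a fixed proportion of $\{r/2\le|x|\le r\}$. By the rescaled weak Harnack inequality, $m(r)-m(2r)$ has a positive lower bound independent of $r$. This is impossible, since $m(r)$ converges.

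Hence $M_0=m_0$, and we take $\beta=m_0\ge m(\frac12)$.
\end{proof}

From now on $p=p^*$. The next proposition shows that a bounded solution which is close to $U$ on a large ball keeps decaying like $U$ far beyond that ball.

\begin{proposition}\label{neck}
Let $u_j$ be positive solutions of (\ref{LE}) in $B_{L_j}$, where $L_j\le\infty$ and $L_j\to\infty$. Suppose that $u_j\le M$ and that $u_j\to U(|x|)$ locally uniformly. Let $S_j$ be positive real numbers with $S_j/L_j\to0$. Then, for all large $j$,
$$
|x|^\alpha u_j(x)\le K:=2\cdot4^\alpha c_*+2\qquad\text{in }\overline B_{S_j}.
$$
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, there is a smallest radius $R_j\le S_j$ such that $R_j^\alpha\max_{\partial B_{R_j}}u_j=K$. By (\ref{asym}), $R_j\to\infty$. The functions $v_j(x)=R_j^\alpha u_j(R_jx)$ are defined in balls exhausting $\R^n$. They satisfy
$$
F(D^2v_j)+\eps_jv_j^p=0,\qquad\eps_j=R_j^{2-\alpha(p-1)}\to0,
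$$
and $v_j\le K|x|^{-\alpha}$ in $B_1$. By Proposition \ref{Lip} we may assume that $v_j\to G$ locally uniformly in $B_1\setminus\{0\}$, where $F(D^2G)=0$.

\smallskip
\emph{Step 1: a lower bound.} For fixed $s>0$, (\ref{Had}) gives
$$
v_j(x)\ge s^\alpha\Big(\min_{\partial B_s}u_j\Big)\big(|x|^{-\alpha}-(R_j/L_j)^\alpha\big)\qquad\text{for }s/R_j\le|x|<L_j/R_j .
$$
Letting $j\to\infty$ and then $s\to\infty$, we obtain
\begin{equation}\label{lower}
v_j\ge c_*|x|^{-\alpha}-o(1)\quad\text{locally uniformly in }\R^n\setminus\{0\}.
\end{equation}

\emph{Step 2: the lower bound is strict.} Take $y_j\in\partial B_1$ with $v_j(y_j)=K$. Apply (\ref{select}) in $B_{1/2}(y_j)$, with $\gamma=\alpha$, to obtain $z_j$ and $\sigma_j$. Set
$$
m_j=v_j(z_j)\ge K,\qquad\ell_j=\min\big\{\sigma_j,(\eps_jm_j^{p-1})^{-1/2}\big\}.
$$
We have $m_j\sigma_j^\alpha\ge4^{-\alpha}K$. Since $\alpha>\mu$, we also have
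$$
m_j(\eps_jm_j^{p-1})^{-\alpha/2}=u_j(R_jz_j)^{1-\alpha/\mu}\ge M^{1-\alpha/\mu}.
$$
Thus $m_j\ell_j^\alpha$ is bounded away from zero.

The function $v_j(z_j+\ell_jx)/m_j$ is bounded by $2^\alpha$ in $B_1$, and the right-hand side of its equation is bounded by $2^{\alpha p}$. By Proposition \ref{Lip}, $v_j\ge m_j/2$ in $\overline B_{\delta\ell_j}(z_j)$ for a fixed $\delta\in(0,1)$. Then (\ref{Had}) gives
$$
v_j(x)\ge\tfrac12m_j(\delta\ell_j)^\alpha\big(|x-z_j|^{-\alpha}-1\big)\qquad\text{for }\delta\ell_j\le|x-z_j|<1 .
$$
Together these bounds yield a fixed $\delta_1\in(0,\frac14)$ such that $v_j\ge K/2$ in $B_{\delta_1}(z_j)$. In this ball $\frac14\le|x|\le2$, so that $v_j-c_*|x|^{-\alpha}\ge1$ there.

By (\ref{lower}) and Lemma \ref{diff}, after the addition of a constant tending to $0$, the function $v_j-c_*|x|^{-\alpha}$ is a nonnegative uniform supersolution in $\{\frac18<|x|<3\}$. The weak Harnack inequality gives, in the limit,
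$$
\min_{\partial B_{1/2}}\big(G-c_*|x|^{-\alpha}\big)>0 .
$$
By (\ref{lower}) and Proposition \ref{pole}, $G=c|x|^{-\alpha}+\beta+o(1)$ as $x\to0$, where
\begin{equation}\label{alt}
\text{either}\quad c>c_*,\qquad\text{or}\quad c=c_*\ \text{ and }\ \beta>0 .
\end{equation}

\emph{Step 3: a strict gradient bound in a shell.} For small $r>0$ let
$$
w_j(x)=\frac{r^\alpha}c\big(v_j(rx)-\beta\big).
$$
By the expansion of $G$, there are positive numbers $\chi(r)$, tending to $0$ with $r$, with the following property. For each small $r$ and all large $j$, $w_j$ satisfies the hypotheses of Proposition \ref{near} with $\eta=\chi(r)r^\alpha$. Consequently, a.e. in $\{2r<|x|<4r\}$,
$$
\frac{|Dv_j|}{v_j^{1+1/\alpha}}\le\alpha c^{-1/\alpha}\big(1+L\chi(r)r^\alpha\big)\Big(1-\frac\beta{v_j}\Big)^{1+1/\alpha}.
$$
In this shell $r^\alpha/C\le1/v_j\le Cr^\alpha$ for large $j$, with $C$ independent of $r$.

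If $c>c_*$, the last two factors tend to $1$ as $r\to0$. If $c=c_*$ and $\beta>0$, their product is at most $(1+L\chi(r)r^\alpha)(1-\beta r^\alpha/C)$, which is less than $1$ for small $r$. By (\ref{alt}) we can therefore fix $r$ and $\tau_0<1$ so that the right-hand side is at most $\tau_0\alpha c_*^{-1/\alpha}$ for all large $j$. In terms of $u_j$ this says
\begin{equation}\label{shell}
|Du_j|\le\tau_0\,\alpha c_*^{-1/\alpha}u_j^{1+1/\alpha}\quad\text{a.e. in }N_j=\{2rR_j<|x|<4rR_j\}.
\end{equation}

\emph{Step 4: conclusion.} Let $\Omega_j=B_{3rR_j}$ and $M_j=\max_{\overline\Omega_j}u_j$. We have $M_j\ge u_j(0)\to1$, whereas $\sup_{N_j}u_j\to0$. For large $j$ the maximum is thus attained at an interior point $x_j$.

Let $\psi_a$ be the functions (\ref{psi}) associated with $U$. By (\ref{asym}),
\begin{equation}\label{psia}
\psi_a(s)=(1+o(1))\,a^{1/\mu-1/\alpha}\,\alpha c_*^{-1/\alpha}s^{1+1/\alpha}\qquad\text{as }s/a\to0,
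\end{equation}
and the exponent $1/\mu-1/\alpha$ is positive. Choose $\tau\in(\tau_0,1)$. By (\ref{shell}) and (\ref{psia}), we can fix $j$ so large that
\begin{equation}\label{strict}
|Du_j|\le\tau\psi_a(u_j)\quad\text{a.e. in }N_j,\quad\text{for all }a\ge M_j .
\end{equation}

Let $a_0>M_j$. Since $u_j$ has a positive minimum on $\overline\Omega_j$, (\ref{psia}) shows that $\psi_a(u_j)\to\infty$ uniformly there as $a\to\infty$. Hence Proposition \ref{main} applies in $\Omega_j$, with $a_1$ large and with $V$ the restriction of $U$ to a sufficiently large compact subinterval of $(0,\infty)$. Letting $a_0\to M_j$, we find that $U_{M_j}^{-1}\circ u_j$ is $1$-Lipschitz in $\Omega_j$.

By Lemma \ref{rigid}, $u_j=U_{M_j}(|x-x_j|)$ in $\Omega_j$. Then $|Du_j|=\psi_{M_j}(u_j)>0$ in $N_j\cap\Omega_j$, which contradicts (\ref{strict}).
\end{proof}

\noindent\emph{Proof of Theorem \ref{th2}.} Suppose first that $u$ is bounded. After rescaling, $\sup u=1$. Take $x_j$ with $u(x_j)\to1$. By Propositions \ref{Lip} and \ref{attained}, a subsequence of $u_j=u(\cdot+x_j)$ converges locally uniformly to $U(|x|)$. If $|x_j|\to\infty$, Proposition \ref{neck} with $L_j=\infty$ and $S_j=|x_j|$ gives
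$$
u(0)=u_j(-x_j)\le K|x_j|^{-\alpha}\to0,
$$
which is impossible. So a subsequence of $x_j$ converges to a point $x_0$, and $u(x)=U(|x-x_0|)$.

It remains to exclude unbounded solutions. Suppose that $u(y_j)\to\infty$, so that $d_j=|y_j|\to\infty$. By (\ref{Had}) with $s=1$ and $L=\infty$, there is $c>0$ such that $u\ge c\,d_j^{-\alpha}$ in $B_{d_j}(y_j)$ for all large $j$. Apply (\ref{select}) in this ball, with
$$
\gamma=\frac{\alpha\mu}{\alpha-\mu},\qquad\text{so that}\quad\frac\alpha\mu-1=\frac\alpha\gamma .
$$
With the resulting $z_j$ and $\sigma_j$, set
$$
M_j=u(z_j),\qquad L_j=\sigma_jM_j^{1/\mu},\qquad u_j(x)=M_j^{-1}u\big(z_j+M_j^{-1/\mu}x\big).
$$
Then $u_j(0)=1$ and $u_j\le2^\gamma$ in $B_{L_j}$. Moreover
\begin{equation}\label{large}
L_j^\alpha\inf_{B_{L_j}}u_j\ge c\Big(\frac{\sigma_j}{d_j}\Big)^\alpha M_j^{\alpha/\gamma}\ge c\,2^{-\alpha}u(y_j)^{\alpha/\gamma}\to\infty .
\end{equation}
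In particular $L_j\to\infty$, and a subsequence of $u_j$ converges to a bounded positive entire solution. By the first part of the proof, this limit is a translate of some $U_a(|x|)$. After a fixed translation and rescaling, and after replacing $L_j$ by a fixed multiple, we may assume that the limit is $U(|x|)$. The left-hand side of (\ref{large}) still tends to infinity.

We can therefore choose $S_j$ with $S_j/L_j\to0$ and $S_j^\alpha\inf_{B_{L_j}}u_j\to\infty$. This contradicts Proposition \ref{neck} on the sphere $\partial B_{S_j}$.\hfill$\Box$

\end{document}
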